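\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,url,hyperref,fullpage}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bu}{\mathbf{u}}
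\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator*{\LIM}{LIM}

\begin{document}

\title{The sharp density threshold for Pythagorean triples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every set of natural numbers of upper multiplicative density greater than $1/3$ contains a Pythagorean triple. The constant $1/3$ is optimal. This strengthens the two-color partition regularity of Pythagorean triples.
\end{abstract}

\maketitle

\section{Introduction}
Erd\H{o}s and Graham asked whether every finite coloring of $\N$ has a monochromatic solution of $x^2+y^2=z^2$. Heule, Kullmann, and Marek \cite{HKM} settled the case of two colors by computer, and Leng \cite{Leng} recently gave an analytic proof of that case. Here we solve the corresponding density problem.

Put $\Gamma=\Q^\times_{>0}$. A \emph{multiplicative F\o lner sequence} is a sequence of finite sets $\Psi_N\subseteq\N$ with $|h\Psi_N\triangle\Psi_N|=o(|\Psi_N|)$ for every $h\in\Gamma$. Call a subset of $\Gamma$ \emph{triple-free} if it contains no solution of $x^2+y^2=z^2$.

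\begin{problem}
How large can a triple-free subset of $\Psi_N$ be?
\end{problem}

An argument of Erd\H{o}s \cite{Erdos} gives a lower bound. The set $\{n:\alpha n^2\bmod 1\in(1/3,2/3)\}$ is triple-free, and it contains each $n$ with probability $1/3$ when $\alpha$ is uniform in $[0,1]$. So every finite set of natural numbers has a triple-free subset containing a third of its elements. By Fatou's lemma, some $\alpha$ also gives a set of upper density at least $1/3$ along $(\Psi_N)$. We show that nothing better is possible.

\begin{theorem}\label{thm:main}
Let $(\Psi_N)$ be a multiplicative F\o lner sequence. The largest triple-free subset of $\Psi_N$ has $(1/3+o(1))|\Psi_N|$ elements. In particular, every $E\subseteq\N$ with
$$\limsup_{N\to\infty}\frac{|E\cap\Psi_N|}{|\Psi_N|}>\frac13$$
contains a Pythagorean triple, and the constant $1/3$ cannot be lowered.
\end{theorem}

Thus, in a coloring with any number of colors, every class of upper density above $1/3$ contains a triple. This includes the two-color theorem, even if only a set of density greater than $2/3$ is colored. We make no claim about colorings all of whose classes have density at most $1/3$.

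Eberhard, Green, and Manners \cite{EGM} proved that Erd\H{o}s's constant $1/3$ is optimal for the equation $x+y=z$, and Eberhard \cite{Eberhard} showed that F\o lner sets are extremal for it. Squaring the elements of $\Psi_N$ strengthens the first of these results.

\begin{corollary}
For every $\varepsilon>0$ there is a finite nonempty set $B$ of perfect squares with no sum-free subset of size greater than $(1/3+\varepsilon)|B|$.
\end{corollary}

We next describe the earlier work on which we build. Frantzikinakis and Host \cite{FH} proved the Gowers uniformity of aperiodic multiplicative functions. Frantzikinakis, Klurman, and Moreira \cite{FKM,FKM2} combined this with concentration estimates to find Pythagorean \emph{pairs} in all sets of positive multiplicative density. Full triples were found for pretentious systems by Frantzikinakis and Mountakis \cite{FM}, and in level sets of multiplicative functions by Azevedo and Moreira \cite{AM}. Our averaging scheme is a variant of those in \cite{FM,Leng}.

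The proof in \cite{Leng} uses only double correlations. Pairwise independence cannot by itself take one below density $1/2$, as the equation $x+y=z$ in $\Z/2\Z$ shows. We therefore have to understand triple correlations, and to exclude behavior like that of Ledrappier's example \cite{Ledrappier}. To find a group behind the triple correlations, we adapt the method of OpenAI's paper on Rokhlin's problem \cite{Rokhlin}, which in turn uses Austin's sated extensions \cite{Austin}. The square array of joinings, the device of making one row a parameter, and the description by unimodular functions in Section~\ref{sec:sated} all come from there. We prove the version we need in full.

When the density exceeds $1/3$, the theorems of Kneser and Kemperman single out a canonical character of finite order on this group. From it we construct, roughly speaking, a multiplicative map $S$ into a field of positive characteristic with $\pm S(x)\pm S(y)=S(z)$ for many Pythagorean triples. An arithmetic argument shows that no such map exists.

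\section{Notation and conventions}
The letter $q$ denotes a prime. Multiplicative functions are completely multiplicative and bounded by $1$. We write $e(x)=e^{2\pi ix}$, and we give the unit circle total length $1$. A \emph{Bohr set} is a set $\{h\in\Gamma:|\chi_i(h)-1|<\varepsilon\text{ for }i\le k\}$, where the $\chi_i$ are characters of $\Gamma$.

For $v=(m,n)$ with $m>n\ge1$, let $P_1=2mn$, $P_2=m^2-n^2$, $P_3=m^2+n^2$, and
$$t=\frac nm,\qquad a=\frac{P_1}{P_3}=\frac{2t}{1+t^2},\qquad b=\frac{P_2}{P_3}=\frac{1-t^2}{1+t^2},\qquad (g_1,g_2,g_3)=(a,b,1).$$
The \emph{five forms} are $m$, $n$, $m-n$, $m+n$, and $m^2+n^2$.

The group $\Gamma$ is dense in $\J=\R_{>0}\times\prod_q\Q_q^\times$, which carries the product topology. Let $\cC\subseteq\widehat\Gamma$ be the Borel subgroup of characters that extend continuously to $\J$. These are the characters that agree at all but finitely many primes with a Dirichlet character times $n^{i\vartheta}$. A character $\chi$ is \emph{aperiodic} if it has mean zero on every arithmetic progression. Otherwise, by the theorems of Hal\'asz and Daboussi--Delange (see \cite{FKM}),
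\begin{equation}\label{eq:pret}
\chi=\chi'\psi,\qquad\text{where }\chi'\in\cC\text{ and }\sum_q\frac{1-\operatorname{Re}\psi(q)}q<\infty.
\end{equation}

A \emph{position} is an element $\tau\in\J$ with $\tau_\infty<1$ and $\tau_q\in q\Z_q$ for all $q$. Substituting $t=\tau$ defines $a(\tau),b(\tau)\in\J$. Given $\tau$ and integers $2\le R<R'$, choose $\epsilon_q\in\{0,1\}$ and $e_q\in[R']$ independently and uniformly for $R<q\le R'$. The resulting random \emph{cell} $C$ consists of those $v$ for which $m$ has no prime factor up to $R'$ and
$$|t/\tau_\infty-1|\le 1/R,\qquad t\in\tau_q(1+q^R\Z_q)\quad(q\le R),\qquad \ord_q(t-\epsilon_q)=e_q\quad(R<q\le R').$$
A cell is the intersection of a sector with a union of residue classes. On it, the $R'$-smooth parts of $P_1,P_2,P_3$ are respectively
\begin{equation}\label{eq:smooth}
2\prod_{q\le R}q^{\ord_q\tau_q}\prod_{\epsilon_q=0}q^{e_q},\qquad\prod_{\epsilon_q=1}q^{e_q},\qquad 1.
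\end{equation}

We need an estimate of Frantzikinakis and Host in a form where the functions may vary with the scale.

\begin{lemma}\label{lem:FH}
Let $N_j\to\infty$, let $f_j,f_{j,2},\dots,f_{j,5}$ be multiplicative, and let $\kappa_j=O(1)$. Suppose that
$$\sum_{n\le xN_j,\ n\equiv n_0\ (Q)}(f_j(n)-\kappa_j)=o(N_j)$$
for all fixed $0<x\le2$, $n_0$ and $Q$. Let $L_1,\dots,L_4$ be the four linear forms in any order. Then for every cell $C$,
$$\E_{v\in C\cap[N_j]^2}\,(f_j(L_1)-\kappa_j)f_{j,2}(L_2)f_{j,3}(L_3)f_{j,4}(L_4)f_{j,5}(m^2+n^2)\to0.$$
\end{lemma}
\begin{proof}
Given $s$ and $\varepsilon$, \cite[Theorem 2.1]{FH} provides, for large $N$, a kernel $\phi$ on a cyclic group of order $\asymp N$ such that $\|f1_{[N]}-(f1_{[N]})*\phi\|_{U^s}\le\varepsilon$ for \emph{every} multiplicative $f$. The spectrum of $\phi$ lies within $O_{s,\varepsilon}(1/N)$ of rationals with denominator $O_{s,\varepsilon}(1)$. Apply this to $f_j$ and to $1$, with $N=2N_j$. The hypothesis gives $((f_j-\kappa_j)1_{[N]})*\phi\to0$ uniformly. Hence $\|f_j-\kappa_j\|_{U^s[2N_j]}\to0$ for every $s$.

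Identify $v$ with $m+in$, and let $F_j(v)$ be the product of $1_{C\cap[N_j]^2}(v)$ and the first four factors. By K\'atai's criterion in $\Z[i]$ (see \cite[Section 9]{FH}), it is enough to show that $\sum_vF_j(\gamma v)\overline{F_j(\gamma'v)}=o(N_j^2)$ for Gaussian primes $\gamma,\gamma'$ whose norms are distinct odd primes. The eight forms $L_i(\gamma v),L_i(\gamma'v)$ are pairwise non-proportional, since $\arg(\gamma/\gamma')\notin\frac\pi4\Z$. So the bound follows from the generalized von Neumann theorem \cite[Proposition 7.1]{GT}, once the congruence conditions are expanded into linear phases.
\end{proof}

Let $N_j\to\infty$. A sequence of sets $W_j\subseteq\N^2$ is \emph{admissible} if there is $\eta>0$ such that, for every cell $C$,
\begin{itemize}
\item $W_j$ has relative density at least $\eta-o(1)$ in $C\cap[N_j]^2$, and
\item $\E_{v\in C\cap W_j\cap[N_j]^2}\chi_1(a)\chi_2(b)\to0$ whenever $\chi_1$ or $\chi_2$ is aperiodic.
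\end{itemize}
By Lemma~\ref{lem:FH}, the choice $W_j=\N^2$ is admissible.

A sequence $(\sigma_r)$ of finitely supported probability measures on positions is \emph{regular} if $b(\tau)\to1$ uniformly on their supports and $\E_{\tau\sim\sigma_r}\chi(a(\tau))\to0$ for all $\chi\in\cC\setminus\{1\}$. The \emph{standard} regular sequence has independent coordinates, as follows. We take $-\log\tau_\infty$ uniform in $\frac1r\Z\cap(r,2r]$. For $q\le r$ we take $\tau_q=q^eu$, with $e$ uniform among the integers in $(r,2r]$ and $u$ uniform among the integers in $[q^r]$ prime to $q$. For $q>r$ we take $\tau_q=q$.

A \emph{good mean} is a functional on bounded functions of $v$ of the form
$$\M F=\LIM_r\,\E_{\tau\sim\sigma_r}\M_\tau F,\qquad \M_\tau F=\LIM_R\,\LIM_{R'}\,\LIM_j\,\E_C\,\E_{v\in C\cap W_j\cap[N_j]^2}F(v),$$
with $(\sigma_r)$ regular and $(W_j)$ admissible. Each $\LIM$ is a positive linear functional on bounded sequences that extends the ordinary limit. Those in $\M_\tau$ may depend on $\tau$ and on the parameters to their left. Unless we say otherwise, $N_j=j$, $W_j=\N^2$, the sequence $(\sigma_r)$ is standard, and all limits are taken along one fixed ultrafilter.

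\begin{prop}\label{prop:char}
For every good mean and every finite complex measure $\sigma$ on $\widehat\Gamma^2$,
$$\M_\tau\int\chi_1(a)\chi_2(b)\,d\sigma=\int_{\cC^2}\chi_1(a(\tau))\chi_2(b(\tau))\,d\sigma,\qquad \M\int\chi_1(a)\chi_2(b)\,d\sigma=\sigma(\{1\}\times\cC).$$
\end{prop}
\begin{proof}
The second formula follows from the first by regularity. For the first, by Fatou's lemma it suffices to fix $\chi_1,\chi_2$ and show that $\limsup_R\limsup_{R'}\limsup_j$ of the absolute error vanishes. If one of the characters is aperiodic, this is admissibility. If both lie in $\cC$, it is continuity.

Otherwise write $\chi_i=\chi_i'\psi_i$ as in \eqref{eq:pret}. The factors $\chi'_i$ are constant on the cells up to $o_{R\to\infty}(1)$. For the $\psi_i$ we use the concentration estimates of \cite{KMPT,FKM2}, as stated in \cite[Propositions 2.1 and 2.2]{FM}. Let $\psi$ be as in \eqref{eq:pret} and let $P$ be one of the five forms. These estimates say that the value of $\psi$ at the $R'$-rough part of $P(v)$ is close to a number depending only on $\psi,P,R',N_j$. As $j\to\infty$, the mean error on each cell is $o_{R'\to\infty}(1)$, uniformly over the cells for fixed $\tau$ and $R$. Restricting to $W_j$ costs a factor $1/\eta$. By \eqref{eq:smooth}, up to these errors our average is bounded in modulus by
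$$\prod_{R<q\le R'}\tfrac12\left|\E_{e\le R'}\psi_1(q)^e+\E_{e\le R'}\psi_2(q)^e\right|.$$
This tends to zero as $R'\to\infty$, because $(\psi_1(q),\psi_2(q))\ne(1,1)$ for infinitely many $q$.
\end{proof}

\section{Reducing to an ergodic-theoretic and an arithmetic result}
A \emph{system} is a standard probability space with a measure-preserving action $(T_h)$ of $\Gamma$. We write $\mu$ for the measure of any system, $hx=T_hx$, and $T_hf=f\circ T_h$. The following object links the two halves of the proof.

\begin{definition}\label{def:obs}
Let $\K$ be a field of characteristic $p\notin\{0,3\}$, let $0<\rho<1/2$, and let $\alpha:\Gamma\to\R^d$ and $S:\Gamma\times\Z^d\to\K^\times$ be homomorphisms. Put $s(h,z)=\alpha(h)-z$. Call $h\in\Gamma$ \emph{small} if $\|s(h,z)\|_\infty<\rho$ for some $z\in\Z^d$, and in that case write $h^\sharp=(h,z)$. Let $\cG$ be the set of $v$ for which $a$ and $b$ are small and, for some choice of signs,
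\begin{equation}\label{eq:relation}
\pm S(a^\sharp)\pm S(b^\sharp)=1.
\end{equation}
These data form an \emph{obstruction} if for every Bohr set $\cB$ there is $c>0$ such that
\begin{equation}\label{eq:large}
\M\{v\in\cG:a,b\in\cB\}\ge c\qquad\text{for every good mean }\M.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:ergodic}
Suppose that an ergodic system $X$ has a subset $A$ with $\mu(A)>1/3$ and $\mu(A\cap T_a^{-1}A\cap T_b^{-1}A)=0$ for all $v$. Then an obstruction exists.
\end{theorem}

\begin{theorem}\label{thm:arith}
No obstruction exists.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorems~\ref{thm:ergodic} and \ref{thm:arith}]
The lower bounds were proved in the introduction. Suppose that along a subsequence there are triple-free sets $E_N\subseteq\Psi_N$ with $|E_N|/|\Psi_N|\to\delta>1/3$. Let $X$ be the compact space of triple-free subsets of $\Gamma$, with $T_hx=x/h$, and let $A=\{x:1\in x\}$. Then $A\cap T_a^{-1}A\cap T_b^{-1}A$ is empty for all $v$. Any weak-$*$ limit point of $\E_{n\in\Psi_N}\delta_{E_N/n}$ is invariant and gives $A$ measure $\delta$. Some ergodic component therefore satisfies the hypothesis of Theorem~\ref{thm:ergodic}, contrary to Theorem~\ref{thm:arith}.
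\end{proof}

\section{Proof of the ergodic-theoretic result}
Let $\M$ be a good mean. For any system $Y$, define an invariant measure $\lambda$ on $Y^3$, the \emph{joining of $\M$}, by
$$\lambda(f_1\otimes f_2\otimes f_3)=\M\int T_af_1\cdot T_bf_2\cdot f_3\,d\mu.$$
This construction is compatible with factor maps. It also has the following \emph{projection property}: if two of the $f_i$ are measurable with respect to a factor, then the third may be replaced by its conditional expectation on that factor.

\subsection{Closed factors}
We begin with a version of the Furstenberg--Zimmer theory (see \cite{Furstenberg}) suited to $\M$. Let $\Pi$ be the spectral projection corresponding to $\cC$, and let $\mathcal I$ be the invariant factor. Proposition~\ref{prop:char} gives, in the weak operator topology,
$$\M T_a=\M T_{a/b}=\E(\,\cdot\mid\mathcal I),\qquad \M T_b=\Pi.$$
The range of $\Pi$ is thus $\{f:\M\|T_bf-f\|_2=0\}$. It contains the constants and is stable under conjugation and absolute values, so $\Pi$ is a conditional expectation.

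Call a factor $U$ of $Y$ \emph{closed} if $\Pi(f\otimes\bar f)=0$ in $Y\times_UY$ for every bounded $f$ with $\E(f\mid U)=0$. This notion does not depend on $\M$. For such $U$ and $f$, any bounded $f'$, and $i\ne j$, we have
\begin{equation}\label{eq:mix}
\M\|\E(T_{g_i}f\cdot T_{g_j}f'\mid U)\|_2^2=0.
\end{equation}
Write $\mu_u$ for the conditional measures of $\mu$ over $U$, and $\lambda_\bu$ for those of $\lambda$ over $\bu=(u_1,u_2,u_3)\in U^3$. By \eqref{eq:mix}, almost every $\lambda_\bu$ is a pairwise independent coupling of $\mu_{u_1},\mu_{u_2},\mu_{u_3}$.

Call $f\in L^2(Y)$ \emph{compact} over a factor $W$ if for every $\varepsilon>0$ there are bounded $f_1,\dots,f_k$ with
$$\M\inf\Big\|T_bf-\sum_{i\le k}1_{E_i}f_i\Big\|_2<\varepsilon,$$
the infimum being over $W$-measurable partitions $(E_i)$. The compact functions form a closed invariant subspace, which contains $L^2(W)$ and is stable under conjugation and absolute values. It is therefore $L^2(W^+)$ for a factor $W^+$.

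\begin{lemma}\label{lem:closure}
\begin{enumerate}[(i)]
\item Every factor $W$ lies in a smallest closed factor $\cl(W)$. It is reached by transfinitely iterating $W\mapsto W^+$.
\item Let $U$ be closed in $Y$, let $Y'$ extend $Y$, and let $W\supseteq U$ be a factor of $Y'$. If $W$ is independent of $Y$ over $U$, then so is $\cl(W)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first prove (ii) with $W^+$ in place of $\cl(W)$. Let $f\in L^\infty(Y)$ have $\E(f\mid U)=0$. Since $Y\times_UY$ is a factor of $Y'\times_WY'$, we have $\M\|\E(T_bf\cdot f'\mid W)\|_2=0$ for every $f'\in L^\infty(Y')$. If $\phi$ is compact over $W$, it follows that $\int f\phi=\M\int T_bf\cdot T_b\phi=0$, as required. In particular $U^+=U$ when $U$ is closed. So the iteration starting from $W$ stays inside every closed factor containing $W$.

By separability the iteration stabilizes. It remains to show that $W^+\ne W$ if $W$ is not closed. Take a bounded $f$ with $\E(f\mid W)=0$ and $H=\Pi(f\otimes\bar f)\ne0$. Put $(H*f)(y)=\int H(y,y')f(y')\,d\mu_w(y')$, where $w$ is the image of $y$. Then $\langle H*f,f\rangle=\|H\|_2^2\neq0$, so $H*f\notin L^2(W)$. On the other hand, $\M\|T_b(H*f)-H*T_bf\|_2=0$. Approximating $H$ by a finite sum of bounded tensors shows that $H*f$ is compact.
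\end{proof}

Let $D(Y)$ be the closure of the trivial factor. It contains all eigenfunctions and the range of $\Pi$, and $D(Y)\subseteq D(Y')$ when $Y'$ extends $Y$.

\begin{lemma}\label{lem:distal}
Let $Y$ be ergodic and let $f_1,f_2,f_3$ be bounded, at least one of them being $D(Y)$-measurable. Then
$$\lambda(f_1\otimes f_2\otimes f_3)=\int f_1\,d\mu\int\Pi f_2\cdot\Pi f_3\,d\mu.$$
\end{lemma}
\begin{proof}
By \eqref{eq:mix} we may assume that all three functions are $D(Y)$-measurable. The formula passes to increasing limits of factors. So we assume it for a factor $W$ and prove it for $W^+$, allowing $f_1\in L^2(W^+)$. After decomposing the spectral measure of $f_1$, there are two cases.

\textbf{Case 1: The spectral measure is carried by one coset $\chi\cC$.} If this coset is $\cC$, take $\chi=1$. The map $h\mapsto\bar\chi(h)T_hf_1$ extends continuously to $\J$. Let $f_\tau$ be its value at $a(\tau)$. Then
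$$\M_\tau\int T_af_1\cdot T_bf_2\cdot f_3=\M_\tau\int f_\tau f_3\cdot\chi(a)T_bf_2.$$
By Proposition~\ref{prop:char}, this is zero if $\chi\notin\cC$, and it is $\int T_{a(\tau)}f_1\cdot f_3\cdot T_{b(\tau)}\Pi f_2$ if $\chi=1$. Averaging over $\tau$ and using regularity gives the formula.

\textbf{Case 2: The spectral measure gives no mass to any coset of $\cC$.} Then $\int f_1=0$, and $\M|\langle T_bf_1,\phi\rangle|^2=0$ for all $\phi\in L^2$. We use the invariance of $\lambda$ to replace each $f_i$ by $T_bf_i$, and we average with respect to $\M$.

By compactness, at the cost of an arbitrarily small error we may replace $T_bf_2$ and $T_bf_3$ by sums $\sum_k1_{E_k}f_{2,k}$ and $\sum_l1_{E'_l}f_{3,l}$ obeying the same uniform bounds. Likewise we may replace $T_bf_1$ by its fiberwise projection $\sum_i\phi_i\zeta_i$, where $\phi_i=\E(T_bf_1\cdot\bar\zeta_i\mid W)$. Here the $\zeta_i$ are finitely many fixed functions whose nonzero restrictions to each fiber over $W$ are orthonormal. Only $\phi_i,E_k,E_l'$ depend on $v$. Each of the finitely many resulting terms has the form
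$$\int\phi_i(w_1)1_{E_k}(w_2)1_{E_l'}(w_3)\,\kappa(w_1,w_2,w_3)\,d\lambda$$
with a fixed $\kappa\in L^2$. By the inductive hypothesis $w_1$ is independent of $(w_2,w_3)$, so $\kappa$ is the kernel of a Hilbert--Schmidt operator. The $\phi_i$ are bounded in $L^2(W)$, and $\M|\langle\phi_i,\phi\rangle|=0$ for each $\phi\in L^2(W)$. Hence each term has mean zero.
\end{proof}

\begin{corollary}\label{cor:rigid}
Let $Y$ be ergodic and let $E$ be $D(Y)$-measurable.
\begin{enumerate}[(i)]
\item In every extension of $Y$, we have $\lambda(E'\times E\times E)\ge\mu(E')\mu(E)^2$ for all measurable $E'$.
\item If a countably valued function $\phi$ on $E$ satisfies $\phi(y_1)=\phi(y_2)$ for $\lambda$-almost every point of $E^3$, then $\phi$ is constant.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (i) follows from the lemma and the projection property. For (ii), let $E'$ be a level set of $\phi$ of positive measure. Then $0=\lambda((E\setminus E')\times E'\times E)\ge\mu(E\setminus E')\mu(E')^2$.
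\end{proof}

\subsection{Sated extensions}\label{sec:sated}
Consider a pairwise independent coupling of three probability spaces. A function of one coordinate is \emph{null} if it is orthogonal to all functions of the other two. The $j$th \emph{active space} is the orthogonal complement of the null functions of the $j$th coordinate. A \emph{relation} is a triple $(\ell_1,\ell_2,\ell_3)$ of unimodular functions, one of each coordinate, whose product is constant.

For a relation we have $|\int\ell_1|=|\int\ell_2||\int\ell_3|$, together with the two symmetric identities. Hence
\begin{equation}\label{eq:dichotomy}
\text{the components of a relation are all constant or all have mean zero.}
\end{equation}
The relations modulo constants thus form a countable group. Distinct elements of this group have orthogonal $j$th components, for each $j$.

A \emph{pair} $(Y,U)$ is a system with a closed factor. A pair $(Y',U')$ \emph{extends} it if $Y'$ extends $Y$, and $U'\supseteq U$ is independent of $Y$ over $U$. The pair $(Y,U)$ is \emph{sated} for $\M$ if in every extension, for all $f\in L^2(Y)$ and all $j$,
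\begin{equation}\label{eq:sated}
\E_\lambda\big(f(y_j)\mid u_j',(y_i')_{i\ne j}\big)=\E_\lambda\big(f(y_j)\mid u_j,(y_i)_{i\ne j}\big).
\end{equation}

Every pair has a sated extension, by the argument of \cite{Austin}. Indeed, the norm of the left side of \eqref{eq:sated} is at most $\|f\|_2$ and does not decrease under extension. Moreover, the inverse limit of a sequence of extensions is a pair that extends each of them. Build such a sequence so that the $n$th step brings one of these norms within $2^{-n}$ of its supremum over all further extensions. Arrange that each $j$, and each $f$ in a countable dense subset of each stage, is treated infinitely often. The inverse limit is then sated.

\begin{prop}\label{prop:relations}
Let $(Y,U)$ be sated for $\M$, and let $j\in\{1,2,3\}$.
\begin{enumerate}[(i)]
\item For almost every $\bu$, the $j$th active space of $\lambda_\bu$ is spanned by the $j$th components of its relations.
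\item Let $\nu$ be the joining of any good mean. Choose $\bu$ according to $\lambda$ and $\tilde\bu$ according to $\nu$, relatively independently over $u_j=\tilde u_1$. Almost surely, the $j$th component of any relation of $\lambda_\bu$ and the first component of any relation of $\nu_{\tilde\bu}$ are proportional or orthogonal.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1: The square.} Let $Y'=(Y^3,\nu)$ and $U'=\cl(U^3)$. The joining of $\M$ on $(Y')^3$ is the law of an array $(y_{ij})_{i,j\le3}$. Its columns are points of $Y'$, and its rows have law $\lambda$.

Let $i\ne k$. By Lemma~\ref{lem:closure}(ii), the pair $(Y',\cl(U^3\vee Y_k))$ extends $(Y,U)$ through the $i$th coordinate. Its closed factor contains $U'\vee Y_k$. Now condition on the $U'$-coordinates $u_1',u_2',u_3'$ of the three columns. The columns are then pairwise independent, and so are the entries within each column. By \eqref{eq:sated}, the law of $y_{ij}$ given $y_{kj}$ and the other two columns is its $\lambda_{\bu_i}$-law given the rest of row $i$, where $\bu_i\in U^3$ is the image of that row. In particular, the rows are pairwise independent, and row $i$ has law $\lambda_{\bu_i}$.

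Let $H_{ij}$ be the $j$th active space of row $i$. Let $K_{ij}\subseteq H_{ij}$ consist of those elements that agree almost surely with a function of the other two entries of column $j$. We shall show that
\begin{itemize}
\item[(a)] $H_{ij}\ominus K_{ij}$ is null for column $j$, and
\item[(b)] $K_{ij}$ is spanned by functions that are components both of a relation of column $j$ and of a relation of row $i$.
\end{itemize}
By symmetry we may take $i=3$.

\textbf{Step 2: Proving (a).} Let $\Theta(F_1,F_2,F_3)=\E F_1F_2F_3$, where $F_j$ is a square-integrable function of column $j$. This trilinear form is bounded, by pairwise independence. Let $\Theta_i$ be its restriction to functions of row $i$.

Call an operator on one argument of a trilinear form \emph{movable} if its effect can be reproduced by an operator on either of the other two arguments. Two movable operators commute modulo null functions, because
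\begin{align*}
\Theta(QQ'F_1,F_2,F_3)&=\Theta(Q'F_1,Q_2F_2,F_3)=\Theta(F_1,Q_2F_2,Q_3'F_3)\\
&=\Theta(QF_1,F_2,Q'_3F_3)=\Theta(Q'QF_1,F_2,F_3).
\end{align*}
In each column, let $Q^{12}$ and $Q^3$ be the conditional expectations on the first two entries and on the third entry. Let $Q$ be either of them. By Step 1, the conditional expectation of $QF_j$ on the other two columns involves only the rows retained by $Q$. Those two columns are independent. So applying $Q$ to any one argument of $\Theta$ has the same effect as applying it to all three, and $Q$ is movable.

Being self-adjoint and movable, $Q^{12}$ and $Q^3$ preserve the $j$th active space of $\Theta$, and they commute on it. Their ranges there are $H_{1j}\otimes H_{2j}$ and $H_{3j}$, since the restriction of $\Theta$ to the first two rows is $\Theta_1\otimes\Theta_2$. This proves (a). It also shows that $Q^3$ maps $H_{1j}\otimes H_{2j}$ onto its subspace $K_{3j}$.

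\textbf{Step 3: Proving (b).} Take $j=1$, the other columns being alike. For $f,f'\in H_{21}$, define an operator $Q_{f,f'}$ on $H_{11}$ by
$$\langle Q_{f,f'}\phi,\phi'\rangle=\langle Q^3(\phi\otimes f),\phi'\otimes f'\rangle.$$
This family is closed under adjoints. Its members are compact, because $\phi\mapsto Q^3(\phi\otimes f)$ has the Hilbert--Schmidt kernel $\E(f\mid y_{11},y_{31})$. Suppose that $\bar f'=\E(f_2f_3\mid y_{21})$ with $f_2\in H_{22}$ and $f_3\in H_{23}$. Then
$$\Theta_1(Q_{f,f'}\phi,\phi_2,\phi_3)=(\Theta_1\otimes\Theta_2)\big(Q^3(\phi\otimes f),\phi_2\otimes f_2,\phi_3\otimes f_3\big),$$
and moving $Q^3$ shows that $Q_{f,f'}$ is movable for $\Theta_1$. Such $f'$ span a dense subspace of $H_{21}$. Hence all the $Q_{f,f'}$ commute, and they have a common orthonormal eigenbasis $(\phi_n)$.

It follows that $Q^3$ preserves each space $\phi_n\otimes H_{21}$. So $K_{31}$ is spanned by nonzero functions of the form $\ell(y_{31})=\phi(y_{11})f(y_{21})$. Conditioning $|\ell|^2$ on $y_{11}$, and then on $y_{21}$, shows that $|\phi|$ and $|f|$ are constant. Thus each $K_{3j}$ is spanned by components of column relations.

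Let $\ell\in K_{31}$ be such a component. As $\ell$ is active, $\Theta_3(\ell,\ell',\ell'')\ne0$ for some $\ell'\in H_{32}$ and $\ell''\in H_{33}$. Applying $Q^{12}$, we may assume that $\ell'\in K_{32}$ and $\ell''\in K_{33}$, and then that both are components of column relations. Multiply the three column relations together. This gives three unimodular functions, one of each row, whose product is constant. The third is $\ell\ell'\ell''$, which has nonzero mean. The rows are pairwise independent, so $\ell\ell'\ell''$ is constant by \eqref{eq:dichotomy}. This proves (b).

\textbf{Step 4: Removing the conditioning.} By the projection property, $\bu_i$ and $u_j'$ are relatively independent over the image $u_{ij}\in U$ of $y_{ij}$.

For (ii), take $i=1$. A relation of $\nu_{\tilde\bu}$ remains a relation when we condition on $u'_j$. If the two given components are not orthogonal, then by (a) and (b) one of the functions in (b) is orthogonal to neither. That function is proportional to both.

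For (i), take $\nu=\lambda$ and $i=j$. Let $\mathcal Z_u$ be the space of functions in $L^2(\mu_u)$ that are null for almost every $\lambda_{\tilde\bu}$ with $\tilde u_j=u$. By separability, for almost every $\bu$ all of $\mathcal Z_{u_j}$ is null for $\lambda_\bu$. Now let $f$ be active for $\lambda_\bu$ and orthogonal to all $j$th components of its relations. By (a) and (b), $f$ is null for column $j$ for almost every $u_j'$ above $u_j$. Averaging over $u'_j$ gives $f\in\mathcal Z_{u_j}$, so $f=0$.
\end{proof}

\subsection{A canonical character}
The constant $1/3$ enters through the next two lemmas. Call a unimodular function \emph{narrow} on a set if it maps almost all of that set into an arc of length less than $1/3$.

\begin{lemma}\label{lem:kneser}
Let $G$ be a compact metrizable abelian group, and let $A_1,A_2,A_3\subseteq G$ have Haar measure greater than $1/3$. If $1_{A_1}*1_{A_2}*1_{A_3}(0)=0$, then some character of finite order $k\ge2$, with $3\nmid k$, is narrow on each $A_j$.
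\end{lemma}
\begin{proof}
Choose a symmetric approximate identity $(\phi_n)$ along which $1_{A_1}*\phi_n$, $1_{A_2}*\phi_n$ and $1_{A_3}*\phi_n*\phi_n$ tend to $1$ almost everywhere on the respective sets. Discard the exceptional points. Then $0\notin A_1+A_2+A_3$, since any solution could be perturbed to a positive measure of solutions.

The sumset $A_1+A_2$ has measure less than $2/3$, which is less than the sum of the measures of $A_1$ and $A_2$. By Kneser's theorem \cite{Kneser}, it is therefore a union of cosets of an open subgroup. So $G$ has a finite quotient in which the images $I_j$ of the $A_j$ satisfy $0\notin I_1+I_2+I_3$. Take such a quotient $\bar G$ of least order $n$, and enlarge $(I_1,I_2,I_3)$ to a maximal triple with this property. By minimality, $I_1+I_2$ has trivial stabilizer. Kneser's inequality then gives $|I_1|+|I_2|-1\le n-|I_3|$. Since each $|I_j|$ exceeds $n/3$, each equals $(n+1)/3$. In particular $3\nmid n$.

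We now use Kemperman's theorem \cite{Kemperman}, in the formulation of \cite{BDM}. It applies to any maximal triple of nonempty sets with $0\notin I_1+I_2+I_3$ and $\sum|I_j|>|\bar G|$. It gives a proper subgroup $H$ such that each $I_j$ contains all but at most one of the $H$-cosets that it meets, and such that one of the following holds.
\begin{itemize}
\item Some $I_j$ lies in a single coset of $H$.
\item The group $\bar G/H$ is cyclic, and the images of the $I_j$ in it are arithmetic progressions whose common difference is one and the same generator.
\end{itemize}
Let $k$ be the index of $H$, and let $I_j$ meet $k_j$ cosets. Then $(k_j-1)n/k\le|I_j|-1<n/3$, so $(k_j-1)/k<1/3$. In the first case $k=2$, so every $k_j$ is $1$. In either case, the character of $\bar G/H$ that sends the generator to $e(1/k)$ is as required.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $\ell,\ell'$ be nonconstant unimodular functions of finite order modulo constants, such that each $\ell^i\ell'^j$ is constant or has mean zero. If both are narrow on the same set of probability greater than $1/3$, then $\ell'$ is proportional to $\ell$ or to $\bar\ell$.
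\end{lemma}
\begin{proof}
After multiplication by constants, $(\ell,\ell')$ is uniformly distributed on a finite subgroup $G$ of $(\R/\Z)^2$. The essential image of the given set has $k>|G|/3$ elements. It lifts to a set $I$ in a box in $\R^2$ with sides less than $1/3$. The set $I+I+I$ injects into $G$, so
$$3k-2\le|I+I+I|\le|G|\le3k-1.$$
If $k=1$, then $|G|=2$ and $\ell=\ell'$. So let $k\ge2$.

Suppose that $I$ is not collinear. Freiman's lemma \cite[Lemma 5.13]{TV} gives $|I+I|\ge3k-3$, and hence $|I+I+I|\ge4k-4$. This forces $k=3$. But then $|I+I+I|=10$, which is too large.

Thus $I$ is collinear, and its differences generate a cyclic group $\Z\delta$. The order of $\delta$ in $G$ is at least $3k-2>|G|/2$, so $\delta$ generates $G$. Each coordinate of $\delta$ is a nonzero multiple of $1/|G|$, of modulus less than $1/(3k-3)<2/|G|$. Hence $\delta=(\pm1,\pm1)/|G|$.
\end{proof}

From now on $X$ and $A$ are as in Theorem~\ref{thm:ergodic}. For an extension $(Y,U)$ of $(X,D(X))$ and a finite set $F\subseteq\Gamma$, put
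$$U_0=\{u:\mu_u(A)>1/3\},\qquad U_F=\{u:hu\in U_0\text{ for all }h\in F\}.$$
These sets are $D(X)$-measurable, and $\mu(U_0)>0$.

\begin{prop}\label{prop:canonical}
There are an extension $(Y,U)$ of $(X,D(X))$, with $Y$ ergodic, and a unimodular function $\ell$ on $Y$ with the following properties.
\begin{enumerate}[(i)]
\item On almost every fiber over $U_0$, the function $\ell$ has finite order $k(u)\ge2$ modulo constants, and $3\nmid k(u)$.
\item For the joining of some good mean and almost every $\bu\in U_0^3$, one of the triples $(\ell^{\pm1},\ell^{\pm1},\ell)$ is a relation of $\lambda_\bu$.
\item For every good mean,
$$\M\int_{U_{\{a,b,1\}}}\Big(1-\max_{\pm,\pm}\big|\E(T_a\ell^{\pm1}\cdot T_b\ell^{\pm1}\cdot\ell\mid U)\big|\Big)\,d\mu=0.$$
\end{enumerate}
\end{prop}
\begin{proof}
Start with an extension that is sated for the default mean. For typical $\bu$, let $G$ be the compact dual of the group of relations of $\lambda_\bu$ modulo constants. Since the circle is divisible, we may choose representatives that form a group and have product $1$. They define maps $\pi_j$ from the three fibers to $G$. These maps are Haar distributed and pairwise independent, and $\pi_1+\pi_2+\pi_3=0$.

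By Proposition~\ref{prop:relations}(i), the $j$th active space consists of the functions of $\pi_j$. As $\lambda_\bu(A^3)=0$, Lemma~\ref{lem:kneser} applies to the sets $A_j=\{\E(1_A\mid\pi_j)>0\}$ whenever $\bu\in U_0^3$. It gives a relation of finite order, prime to $3$, whose components are nonconstant and narrow on $A$. Choose such a relation measurably in $\bu$.

By Corollary~\ref{cor:rigid}(i), the event $\bu\in U_0^3$ has positive probability given almost any $u_1\in U_0$. Proposition~\ref{prop:relations}(ii) and Lemma~\ref{lem:unique} now show that the $j$th component of the chosen relation is, up to constants and conjugation, a function of $u_j$ alone, and the same function for each $j$. A measurable choice of representatives defines $\ell$ over $U_0$, and we put $\ell=1$ elsewhere. This gives (i) and (ii), and $\ell$ is narrow on $A$ in each fiber over $U_0$.

Next we pass to an ergodic component $Y_\omega$. Since $\mathcal I\subseteq U$ and spectral measures disintegrate, almost every component is a pair extending $(X,D(X))$. The mean must be adjusted, because generalized limits need not commute with integration. Regard the triple correlations on $Y_\omega$ of a countable dense family of functions, suitably weighted, as an element of $L^2(d\omega;\ell^2)$. The weak generalized limit of a bounded sequence in this space lies in the closed convex hull of every tail. It is therefore the almost everywhere limit of convex combinations of later and later terms. Working from the inside out, replace each of the countably many limits in the mean by an ultrafilter limit along such combinations. We obtain a good mean $\M^*$ whose joining on almost every $Y_\omega$ is the conditional measure of $\lambda$ given $\omega$. We fix a typical $\omega$, and (i) and (ii) persist.

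Finally, let $\M$ be any good mean, and pass to a further extension $(Y',U')$ that is sated for $\M$. As above, almost every $\lambda_\bu$ with $\bu\in U_0^3$ has a narrow relation. Apply Proposition~\ref{prop:relations}(ii), with $\nu$ the joining of $\M^*$, together with Lemma~\ref{lem:unique}. They show that the components of this relation are proportional to $\ell^{\pm1}$. So $\ell(y_1)^{\pm1}\ell(y_2)^{\pm1}\ell(y_3)$ is constant given $\bu$, where the signs and the constant are measurable functions of $\bu\in U_0^3\subseteq(U')^3$. Approximate these functions by ones that are constant on the pieces of a finite partition of $U_0^3$ into product sets. The definition of $\lambda$ then gives (iii) with $U'$ in place of $U$. This is the same statement, since $U'$ is independent of $Y$ over $U$.
\end{proof}

\subsection{Constructing the field}
\begin{proof}[Proof of Theorem~\ref{thm:ergodic}]
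Take $(Y,U)$ and $\ell$ from Proposition~\ref{prop:canonical}. The components of a relation have the same order, so $k(u)$ is a constant $k$ by Corollary~\ref{cor:rigid}(ii). Fix a prime $p\mid k$; then $p\ne3$. When $hu\in U_0$, let $\xi_h$ be the class of $T_h\ell^{k/p}$ in the group of unimodular functions on the fiber over $u$, modulo constants. We write this group additively. The $\xi_h$ are nonzero and span a vector space over $\F_p$.

\textbf{Step 1: The linear dependences do not depend on the fiber.} Call a finite set $F\subseteq\Gamma$ a \emph{face} if $\mu(U_F)>0$. For $u\in U_F$, the \emph{type} of $F$ at $u$ is the space of linear dependences among $(\xi_h)_{h\in F}$, taken up to changes of sign of the individual vectors.

For almost every $\bu\in U_F^3$ and each $h\in F$, one of the triples $(T_h\ell^{\pm1},T_h\ell^{\pm1},T_h\ell)$ is a relation of $\lambda_\bu$. By \eqref{eq:dichotomy}, the types of $F$ at $u_1$ and $u_2$ agree. By Corollary~\ref{cor:rigid}(ii), the type is therefore almost everywhere constant on $U_F$. Consequently $F$ and $hF$ have the same type. Moreover, by \eqref{eq:dichotomy} and Corollary~\ref{cor:rigid}(i), on almost every fiber over $U_F$ each monomial in $(T_h\ell)_{h\in F}$ is constant or has mean zero.

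Call $v$ \emph{exact} if $\{a,b,1\}$ is a face whose type includes a dependence $\pm\xi_a\pm\xi_b=\xi_1$. For a face $F\ni1$, call $v$ \emph{$F$-exact} if, in addition, $F_v=aF\cup bF\cup F$ is a face and the spans of the vectors indexed by $aF$, $bF$ and $F$ meet pairwise in $0$. For every good mean,
\begin{equation}\label{eq:exact}
\M\big[\mu(U_{\{a,b,1\}})1_{v\text{ not exact}}\big]=0,\qquad\M\big[\mu(U_{F_v})1_{v\text{ not }F\text{-exact}}\big]=0.
\end{equation}
The first identity follows from Proposition~\ref{prop:canonical}(iii). For the second, suppose that two of the spans meet nontrivially. Then on each fiber over $U_{F_v}$, two monomials of mean zero from a fixed finite list, translated by $g_i$ and $g_j$ with $i\ne j$, have constant product. So \eqref{eq:mix} applies.

Now fix a typical $u$. Put $\cN_F=\{h:hu\in U_F\}$, and let $V\ne0$ be the span of all the $\xi_h$.

\begin{claim}\label{claim:span}
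Let $F\ni1$ be a face. The vectors $\xi_h$ with $h\in\cN_F$ span $V$. The hypergraph on $\cN_F$ whose edges are the sets $\{ha,hb,h\}\subseteq\cN_F$, with $v$ being $F$-exact, is connected. A linear map of $V$ with $\xi_h\mapsto\pm\xi_h$ for all $h\in\cN_F$ is $\pm1$.
\end{claim}
\begin{proof}
Let $E'$ be the set of $u'\in U_0$ for which no exact $v$ has both $(b/a)u'$ and $(1/a)u'$ in $U_F$. By \eqref{eq:exact} we have $\lambda(E'\times U_F\times U_F)=0$, so $E'$ is null by Corollary~\ref{cor:rigid}(i). Hence each $\xi_h$ equals $\pm\xi_{hb/a}\pm\xi_{h/a}$, with both indices in $\cN_F$.

Next, for each $u$, color the components of the hypergraph by independent fair coins. This defines an extension of $Y$. In almost every ergodic component of it, the color of the vertex $1$ is a function on $U_F$ to which Corollary~\ref{cor:rigid}(ii) applies, by \eqref{eq:exact}. So almost surely all vertices receive the same color, and there is only one component.

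For the last assertion we may assume that $p$ is odd. If the three signs on an edge were not equal, comparing the dependence on that edge with its image would show that one of the three vectors is zero. So all the signs agree.
\end{proof}

\textbf{Step 2: Shift operators.} Let $\{1,x\}$ be a face. Since types are invariant under translation, a compactness argument gives an injective linear map $\Sigma(x)$ with $\xi_h\mapsto\pm\xi_{hx}$ for all $h\in\cN_{\{1,x\}}$. By the claim, it is an automorphism of $V$ and is unique up to sign. We regard it as an element of $\mathrm{GL}(V)/\{\pm1\}$. The claim also gives
\begin{equation}\label{eq:cocycle}
\Sigma(x)\Sigma(x')=\Sigma(xx')\qquad\text{if }\{1/x',1,x\}\text{ is a face.}
\end{equation}

Let $v$ be exact and let $F=\{a,b,1\}$. Choose representatives $\Sigma_a,\Sigma_b$ of $\Sigma(a),\Sigma(b)$ so that $Z=1-\Sigma_a-\Sigma_b$ kills $\xi_h$ for one $h\in\cN_F$. For every $h\in\cN_F$, the vector $Z\xi_h$ lies in the span indexed by $hF$. If $Z$ kills one vector on an edge of the hypergraph, then the images of the other two agree up to sign and lie in spans that meet in $0$. So $Z$ kills all three. The claim gives $Z=0$, that is,
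\begin{equation}\label{eq:operator}
\Sigma_a+\Sigma_b=1.
\end{equation}

\textbf{Step 3: A homomorphism on a Bohr set.} Let $f$ be the conditional expectation of $1_{U_0}$ on the Kronecker factor of $Y$. There is a Bohr set $\cB_0$ with $\int f\cdot T_hf\cdot T_{1/h'}f>0$ for all $h,h'\in\cB_0$. By the Jacobs--de Leeuw--Glicksberg theorem \cite[Chapter 16]{EFHN}, there are $x_n\in\Gamma$ such that $T_{x_n}$, and hence also $T_{1/x_n}$, tends weakly to the projection on that factor.

Thus $\{1/(h'x_l),1,hx_n\}$ is a face when $h,h'\in\cB_0$, $n$ is large, and $l$ is large in terms of $n$. In this range,
\begin{equation}\label{eq:generic}
\Sigma(hx_n)\Sigma(h'x_l)=\Sigma(hh'x_nx_l).
\end{equation}
Comparing the pairs $(h,1)$ and $(1,h)$ gives $\Sigma(x_n)^{-1}\Sigma(hx_n)=\Sigma(hx_l)\Sigma(x_l)^{-1}$. Both sides are therefore eventually constant, with a common value $\tilde\Sigma(h)$. The left side of \eqref{eq:generic} equals $\Sigma(x_n)\tilde\Sigma(h)\tilde\Sigma(h')\Sigma(x_l)$. So the $\tilde\Sigma(h)$ commute, and $\tilde\Sigma(h)\tilde\Sigma(h')=\tilde\Sigma(hh')$ whenever $h,h',hh'\in\cB_0$. If $h\in\cB_0$ and $\{1,h\}$ is a face, then so is $\{1/x_l,1,h\}$ for large $l$, because $f>0$ almost everywhere on $U_0$. In that case $\tilde\Sigma(h)=\Sigma(h)$, by \eqref{eq:cocycle}.

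As $\Gamma$ is free abelian, the characters defining $\cB_0$ lift to a homomorphism $\alpha:\Gamma\to\R^d$. Define $s$ as in Definition~\ref{def:obs}, and write $\Gamma\times\Z^d$ additively for the moment. Then $(h,z)\mapsto\tilde\Sigma(h)$ is a local homomorphism on the set where $s$ is close to $0$.

We extend it as follows. Let the subspace $L\subseteq\R^d$ be the identity component of the closure of the image of $s$; it is open in that closure. Choose $y_1,\dots,y_{d'}$ so that the $s(y_i)$ form a basis of $L$ consisting of very short vectors. Each $y\in s^{-1}(L)$ can be written as $y_0+\sum n_iy_i$, where the coordinates of $s(y_0)$ in this basis lie in $[-2,2]$. The value $\tilde\Sigma(y_0)\prod\tilde\Sigma(y_i)^{n_i}$ does not change when one $n_i$ changes by $1$ within the permitted range, so it depends only on $y$. Using representations with coordinates in $[-1,1]$, we see that it defines a homomorphism on $s^{-1}(L)$. If $\rho$ is small enough, this homomorphism sends $h^\sharp$ to $\tilde\Sigma(h)$ for every small $h$.

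\textbf{Step 4: The obstruction.} Consider the exact $v$ for which $a$ and $b$ are small. Any two of the associated operators $\Sigma_a,\Sigma_b$ commute up to sign. Conjugating \eqref{eq:operator} by any one of these operators gives $\pm\Sigma_a\pm\Sigma_b=1$. For odd $p$, this is compatible with \eqref{eq:operator} only if both signs are positive. So the operators commute.

Together with their inverses, they generate a nonzero commutative $\F_p$-algebra. Map it to an algebraically closed field $\K$. We obtain a homomorphism to $\K^\times/\{\pm1\}$ from the subgroup generated by these $a^\sharp$ and $b^\sharp$. It extends to $\Gamma\times\Z^d$, since the target is divisible. It then lifts to a homomorphism $S$ into $\K^\times$, since the source is free abelian. By \eqref{eq:operator}, every exact $v$ with $a,b$ small lies in $\cG$.

It remains to verify \eqref{eq:large}. We may assume that $\cB$ consists of small elements. Take an ergodic joining of $Y$ with the group rotation given by the characters that define $\cB$. Let $E$ be the intersection of $U_0$ with a tiny ball in that group, chosen so that $\mu(E)>0$. By Corollary~\ref{cor:rigid}(i), every good mean satisfies $\M\mu(E\cap T_a^{-1}E\cap T_b^{-1}E)\ge\mu(E)^3$. The intersection is empty unless $a,b\in\cB$, and by \eqref{eq:exact} the non-exact $v$ contribute nothing. So \eqref{eq:large} holds with $c=\mu(E)^3$.
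\end{proof}

\section{Proof of the arithmetic result}
Suppose that an obstruction exists. We may assume that $\K$ is generated by the image of $S$. Abbreviate $S(h,0)$ to $S(h)$, and let $\K_*$ be the subfield generated by $S(\{1\}\times\Z^d)$. By \eqref{eq:relation}, every $v\in\cG$ satisfies
\begin{equation}\label{eq:homog}
\zeta_1S(P_1)+\zeta_2S(P_2)=S(P_3)\qquad\text{for some }\zeta_1,\zeta_2\in\K_*^\times.
\end{equation}
Our first proposition rests on the fact that a new field element cannot enter only one term of this equation.

\begin{prop}\label{prop:fg}
The field $\K$ is finitely generated.
\end{prop}
\begin{proof}
Fix $c>0$ such that $\M(\cG)\ge c$ for all good means. Let $\K_j$ be generated over $\K_*$ by the $S(q)$ with $q\le j$, and let $\cP_j=\{q:S(q)\notin\K_j\}$.

\textbf{Step 1: The sum $\sum_{q\in\cP_j}1/q$ converges for some $j$.} Suppose not, and fix a small $\eta>0$. Let $N=N_j$ be the least integer for which $\beta_1+\beta_2\ge\eta$, where
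$$\beta_1=\sum_{q\in\cP_j,\ q\le N}\frac1q,\qquad\beta_2=\sum_{q\in\cP_j,\ q\le N^2,\ q\equiv1\ (4)}\frac1q.$$
Then $N_j\to\infty$ and $\beta_1+\beta_2=\eta+o(1)$. Let $\theta_j$ be the indicator of the integers with no prime factor in $\cP_j$. Put $W_j=\{v:\theta_j(P_1P_2P_3)=0\}$.

Fix a cell $C$ and choose $v$ uniformly from $C\cap[N]^2$. Let $\delta$ be an integer prime to the modulus of $C$. A given linear form is divisible by $\delta$ with probability $(1+o(1))/\delta$ if $\delta\le N/\log N$, and with probability $O_C(1/\delta)$ in general. The same holds for divisibility of $m+in$ by a Gaussian integer $\delta$, with $1/|\delta|^2$ in place of $1/\delta$. In both cases, the $\delta$ with boundedly many prime factors and $N/\log N<|\delta|\le2N$ have total weight $o(1)$. Also, the probability that one of the five forms is divisible by the square of a prime in $\cP_j$ is $O_C(\sum_{q>j}q^{-2})=o(1)$.

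Let $\omega_P$ count the primes in $\cP_j$ that divide the form $P$. Put $\beta_P=\beta_1$ for the linear forms and $\beta_P=2\beta_2$ for $m^2+n^2$. The preceding estimates give
\begin{equation}\label{eq:moments}
\E\,\omega_P=\beta_P+o(1),\qquad\E\,\omega_P(\omega_P-1)\le\beta_P^2+o(1).
\end{equation}
In particular, $W_j$ has relative density at least $\eta/4$ for large $j$.

Next write $\theta_j(n)=\sum_{\delta\mid n}(-1)^{\Omega(\delta)}$, where $\delta$ runs over squarefree products of primes in $\cP_j$ and $\Omega$ counts prime factors. Those $\delta\le2N$ with $\Omega(\delta)=k$ have $\sum1/\delta\le(\beta_1+o(1))^k/k!$. So the terms with $\delta>N/\log N$ contribute $o(N)$ to any sum over $n\le2N$. Summing the remaining terms, we find that $\theta_j$ satisfies the hypothesis of Lemma~\ref{lem:FH} with $\kappa_j=\sum_{\delta\le N/\log N}(-1)^{\Omega(\delta)}/\delta$. In the same way, $\chi\theta_j$ satisfies it with $\kappa_j=0$ for each aperiodic $\chi$.

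The second of these facts shows that $(W_j)$ is admissible, since $1_{W_j}=1-\theta_j(P_1P_2P_3)$. The first shows that the events $\omega_P\ge1$ are asymptotically pairwise independent, since of any two forms at least one is linear. Together with \eqref{eq:moments}, it follows that $P_1P_2P_3$ has two or more prime factors in $\cP_j$, counted with multiplicity, with probability $O(\eta^2)+o(1)$. The implied constant is absolute.

If $P_1P_2P_3$ has exactly one such factor, then exactly one term of \eqref{eq:homog} would lie outside $\K_j$, so $v\notin\cG$. The good mean built from $(N_j,W_j)$ therefore has $\M(\cG)=O(\eta)$. For small $\eta$ this is a contradiction.

\textbf{Step 2: For this $j$, the extension $\K/\K_j$ is finite.} Otherwise there are $h_1,\dots,h_k\in\N$, with $k>4/c$, such that the $S(h_i)$ are linearly independent over $\K_j$. Obtain $\tau^{(i)}$ from $\tau$ by multiplying each $\tau_q$ by $q^{\ord_qh_i}$. The images of the standard measures under $\tau\mapsto\tau^{(i)}$ are regular. So each of the $k$ resulting means gives $\cG$ mass at least $c$.

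Couple their cells by using the same $\tau,R,R',\epsilon_q,e_q$. We find coupled cells $C_1,\dots,C_k$, with $R$ and $R'$ arbitrarily large, in which the upper relative densities of $\cG$ have sum greater than $4$. In each cell, the $v$ for which $P_1P_2P_3$ has a prime factor $q>R'$ in $\cP_j$ have upper relative density at most $6\sum_{q\in\cP_j,\,q>R'}1/q$. We may assume that this is less than $1/k$. So at least three of the cells contain a point of $\cG$ with no such factor.

By \eqref{eq:smooth}, at such a point of $C_i$ we have
$$S(P_1)\in\gamma_1S(h_i)\K_j^\times,\qquad S(P_2)\in\gamma_2\K_j^\times,\qquad S(P_3)\in\K_j^\times,$$
where $\gamma_1,\gamma_2\in\K^\times$ do not depend on $i$. By \eqref{eq:homog}, three of the elements $\gamma_1S(h_i)$ lie in $\K_j+\gamma_2\K_j$. This contradicts their independence.
\end{proof}

We finish by playing the Frobenius map against the local arithmetic of $\Q$.

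\begin{proof}[Proof of Theorem~\ref{thm:arith}]
The field $\F_p((\varpi))$ has infinite transcendence degree. So by Proposition~\ref{prop:fg} we may embed $\K$ in a local field $\F((\varpi))$, with $\F$ finite. Let $w$ be its valuation. For $y=(h,z)$ we may write
$$w(S(y))=\omega(h)+\beta\cdot s(y),$$
where $\beta\in\R^d$ and $\omega:\Gamma\to\R$ is a homomorphism.

For a continuous compactly supported $\varphi\ge0$ on $\R^d$ and $k\ge1$, define
$$\phi_k(h)=\sum_{z\in\Z^d}\varphi(s(h,z))\,1\big[S(h,z)\in\varpi^\Z(1+\varpi^k\F[[\varpi]])\big].$$
Let $G_k$ be the finite group $\F((\varpi))^\times/\varpi^\Z(1+\varpi^k\F[[\varpi]])$. Then $\phi_k(h)$ is a continuous function of the image of $h$ in the compact group $(G_k\times\R^d)/\Z^d$. So $\phi_k$ is a uniform limit of linear combinations of characters.

Take $k=1$ and $\varphi$ concentrated near $0$. We find a Bohr set of small elements $h$ for which $S(h^\sharp)$ has leading coefficient $1$ and $|\beta\cdot s(h^\sharp)|\le1/2$. Let $\cG'$ consist of the $v\in\cG$ with $a,b$ in this set, and let $c$ be the corresponding constant in \eqref{eq:large}.

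\textbf{Step 1: Valuations.} For $v\in\cG'$, the elements $S(a^\sharp)$ and $S(b^\sharp)$ cannot both be units. Indeed, \eqref{eq:relation} would then give $\pm1\pm1=1$ in $\F$, which is impossible as $p\ne3$. Hence $\omega\ne0$, and $\chi_\vartheta=e(\vartheta\omega)$ is nontrivial for all but countably many $\vartheta\in\R$.

Apply Proposition~\ref{prop:char} with Gaussian measures in $\vartheta$. For every good mean and every $k$, it shows that the events $|\omega(a)|\le k$ and $|\omega(a/b)|\le k$ have mass zero. The least valuation in \eqref{eq:relation} is attained at least twice. Therefore the set
$$\cG_k=\{v\in\cG':w(S(a^\sharp))\ge k,\ S(b^\sharp)=1\pm S(a^\sharp)\}$$
has mass at least $c$, for every $k\ge1$ and every good mean.

In particular, $|\omega(b)|\le1/2$ on a set of positive mass. By Proposition~\ref{prop:char} again, the subgroup $\{\vartheta:\chi_\vartheta\in\cC\}$ has positive Lebesgue measure, so it is all of $\R$. For $x\in\J$, the map $\vartheta\mapsto\chi_\vartheta(x)$ is a measurable character of $\R$, and so it equals $e(\vartheta\omega(x))$ for a real number $\omega(x)$. This extends $\omega$ to a homomorphism on $\J$. The extension is continuous, because $x_n\to1$ implies $e(\vartheta\omega(x_n))\to1$ for every $\vartheta$.

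\textbf{Step 2: Comparing positions.} Fix an integer $I>4/c$. For $r$ large, $\tau$ in the support of the standard measure $\sigma_r$, and $0\le i<I$, there is a position $\tau^{[i]}$ such that
\begin{equation}\label{eq:frob}
b(\tau^{[i]})=b(\tau)^{p^{2i}},\qquad \tau^{[i]}/\tau\to p^i\ \text{ in $\J$, uniformly as }r\to\infty.
\end{equation}
Indeed, with $l=p^{2i}$, the equation $b(t')=b(t)^l$ reads
$$t'^2=\frac{(1+t^2)^l-(1-t^2)^l}{(1+t^2)^l+(1-t^2)^l}=lt^2\cdot\frac{1+\binom l3t^4/l+\cdots}{1+\binom l2t^4+\cdots}.$$
For $q\nmid2p$ the last fraction lies in $1+q\Z_q$. At each fixed place it tends to $1$ as $r\to\infty$. So it is a square at every place once $r$ is large, and we take the square root nearest to $1$. By \eqref{eq:frob}, the images of the standard measures under $\tau\mapsto\tau^{[i]}$ are regular.

Now choose $\varphi$ with $\varphi\ge1$ on $[-p^{2I},p^{2I}]^d$. Let $\mathfrak m$ be the positive functional on uniform limits of linear combinations of characters given by $\mathfrak m(\phi)=\M\phi(b)$. By Proposition~\ref{prop:char}, $\mathfrak m(\chi)=1_\cC(\chi)$. The functions $\phi_k$ are nonnegative and decrease with $k$, so there is $k_0$ with
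$$\mathfrak m(\phi_{k_0}-\phi_k)<c^2/4\qquad\text{for all }k\ge k_0.$$
We may take $k_0>I|\omega(p)|+3$.

By Step 1, there are arbitrarily large $r$, and $\tau$ in the support of $\sigma_r$, with $\sum_{i<I}\M_{\tau^{[i]}}(\cG_{k_0})\ge3cI/4$. Since $I>4/c$, two of the terms, say those with indices $i<i'$, are at least $c/2$. Put $l=p^{2(i'-i)}$. Choose $v$ according to $\M_{\tau^{[i]}}$ and $v'$ according to $\M_{\tau^{[i']}}$, and write $a',b'$ for the ratios attached to $v'$.

By the continuity of $\omega$, outside a set of mass zero the valuations of $S(a^\sharp)$ and $S(a'^\sharp)$ lie within $1$ of $\omega(a(\tau^{[i]}))$ and $\omega(a(\tau^{[i']}))$ respectively. If $r$ is large, \eqref{eq:frob} then gives
\begin{equation}\label{eq:close}
|w(S(a'^\sharp))-w(S(a^\sharp))|\le I|\omega(p)|+3<k_0.
\end{equation}
Fix $k\ge k_0$ larger than $\omega(a(\tau^{[i']}))+1$.

By Proposition~\ref{prop:char} and \eqref{eq:frob}, the iterated mean of $\chi(b'/b^l)$ is $1_\cC(\chi)$ for every character $\chi$. So the iterated mean of $(\phi_{k_0}-\phi_k)(b'/b^l)$ is less than $c^2/4$. The pairs $(v,v')\in\cG_{k_0}^2$ have mass at least $c^2/4$, and all of them satisfy $S(b'^\sharp)\equiv S(b^\sharp)^l\equiv1\pmod{\varpi^{k_0}}$. Hence some such pair satisfies \eqref{eq:close}, has $w(S(a'^\sharp))<k$, and obeys
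$$S(b'^\sharp)\equiv S(b^\sharp)^l\pmod{\varpi^k}.$$
Since $l$ is a power of the characteristic, this congruence says that $S(a'^\sharp)\equiv\pm S(a^\sharp)^l\pmod{\varpi^k}$. Therefore
$$w(S(a'^\sharp))-w(S(a^\sharp))=(l-1)\,w(S(a^\sharp))\ge k_0,$$
contrary to \eqref{eq:close}. This proves Theorem~\ref{thm:arith}, and with it Theorem~\ref{thm:main}.
\end{proof}

\end{document}
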